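\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\fk}{\mathfrak}
\newcommand{\ww}{\mathbf w}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\title{Arithmeticity for Analytic Cartan Actions of $\R^k$ with Positive Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a real-analytic action of $\R^k$, $k\ge2$, on a compact manifold of any dimension, with an ergodic hyperbolic measure whose coarse Lyapunov foliations are one dimensional and all carry entropy. Opposite exponents are allowed, and no uniform hyperbolicity is assumed. We prove that either one of finitely many canonical time changes has a flow of positive entropy as a factor, or the action is analytically conjugate on an open set of full measure to a homogeneous action, up to a finite quotient. The models include Weyl chamber flows. This is a non-uniformly hyperbolic counterpart of the Spatzier--Vinhage classification. In the analytic category it takes the arithmeticity theorems of Katok--Rodriguez Hertz and Uzman beyond maximal rank and beyond tori.
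\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Results}

Let $M$ be a compact real-analytic manifold and $k\ge2$. Let $\alpha$ be a locally free real-analytic action of $\R^k$ on $M$, and $\mu$ an ergodic invariant Borel probability measure. We call $(\mu,\alpha)$ a \textbf{Cartan system} if its Oseledets splitting has the form
\[
TM=T\mathcal O\oplus\bigoplus_{\chi\in\Delta}E^\chi ,
\]
where $\mathcal O$ is the orbit foliation, each $E^\chi$ is a line field, and the exponents $\chi\in\Delta$ are nonzero linear functionals, no two of them positively proportional. Each $E^\chi$ is tangent to a Lyapunov foliation $W^\chi$. The system has \textbf{full entropy} if the conditional measures of $\mu$ on every $W^\chi$ are nonatomic. This holds, for instance, if $\mu$ is absolutely continuous.

For each $\chi$, Kalinin, Katok and Rodriguez Hertz \cite{KKRH} constructed a measurable time change $\beta^\chi$ of $\alpha$ that stretches $E^\chi$ by exactly $e^{\chi(t)}$ in a suitable norm. It preserves a probability measure equivalent to $\mu$. On the space $Z^\chi$ of ergodic components of $\beta^\chi|_{\ker\chi}$, the group $\R^k/\ker\chi\cong\R$ acts by a measure preserving flow. We call this rank one factor of $\beta^\chi$ the \textbf{Lyapunov factor} of $\chi$. It depends on no choices; see Section~\ref{s:hyp}.

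\begin{thm}\label{main}
Let $(\mu,\alpha)$ be a real-analytic Cartan system of full entropy. Then either some Lyapunov factor has positive entropy, or there are
\begin{itemize}
\item a simply connected Lie group $L$, a lattice $\Gamma<L$ and an embedding $\iota:\R^k\to L$,
\item a finite group $F$ of affine transformations of $L/\Gamma$ commuting with the translations $\iota(t)$, and
\item an open set $\mathcal U\subset L/\Gamma$ of full measure, invariant under $\iota(\R^k)$ and $F$, on which $F$ acts freely,
\end{itemize}
together with an analytic diffeomorphism
\[
\Phi:F\backslash\mathcal U\longrightarrow\Phi(F\backslash\mathcal U)\subset M
\]
onto an open set, which conjugates $\iota$ to $\alpha$ and carries Haar measure to $\mu$. Furthermore,
\begin{itemize}
\item $L=R_1\rtimes S$, where $R_1$ is solvable, $S$ is split semisimple or trivial, and $\Gamma\cap R_1$ is cocompact in $R_1$;
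\item the image of $\Gamma$ in $\Ad S$ is a lattice whose irreducible factors have real rank at least two, and so it is arithmetic.
\end{itemize}
\end{thm}

\begin{rem}
For a homogeneous action one can take $\beta^\chi=\alpha$. The Lyapunov factors are points for the Weyl chamber flow of an irreducible higher rank lattice, and they are geodesic flows for a product of geodesic flows of hyperbolic surfaces. The examples of Vinhage \cite{V} show why the first alternative allows a time change. The blow-ups of Katok and Lewis \cite{KL} show why $\Phi$ is only defined on an open set.
\end{rem}

In the corollaries we assume that $(\mu,\alpha)$ is a real-analytic Cartan system of full entropy whose Lyapunov factors have zero entropy.

\begin{cor}\label{c1}
On an invariant open set of full measure, $\mu$ has a positive analytic density, the $E^\chi$ are analytic, and each $E^\chi$ has an analytic norm with $\|D\alpha_t|_{E^\chi}\|=e^{\chi(t)}$.
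\end{cor}

\begin{cor}\label{c2}
Suppose $\alpha$ is the suspension of an action of $\Z^k$. Then, on an open set of full measure, that action is analytically conjugate to an affine action on a finite quotient of a finite union of nilmanifolds. The numbers $e^{\chi(t)}$, $t\in\Z^k$, are algebraic units.
\end{cor}

\begin{cor}\label{c3}
Suppose $(\mu,\alpha)$ is weakly mixing. Then $S$ has rank at least two, $\Delta$ contains its root system, and a finite quotient of a Weyl chamber flow on an arithmetic quotient of $\Ad S$ is a factor of $(\mu,\alpha)$.
\end{cor}

\subsection{History and Context}

The geometric approach to measure rigidity begins with Katok and Spatzier \cite{KS}, who used recurrence along Lyapunov hyperplanes to show that conditional measures are translation invariant. It was carried over to nonlinear actions in \cite{KK,KKRH}. For maximal rank, where there are $k+1$ exponents in general position, positive entropy implies absolute continuity \cite{KKRH}. It also implies arithmeticity, by Katok and Rodriguez Hertz \cite{KRH16} for $\Z^k$ and by Uzman \cite{U} for $\R^k$. In both cases the model comes from a torus.

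The program of \cite[Section 8.3]{KKRH} asks for such results when rank and dimension are unrelated. Absolute continuity was proved in \cite{KRH10} under full entropy, when the exponents are simple and no two are proportional. That condition excludes every Weyl chamber flow, since the roots of a semisimple group come in opposite pairs. Theorem~\ref{main} allows such pairs, and it allows resonances. As far as we know, it is the first result in this program whose conclusion includes semisimple models. When no other exponent is proportional to $\chi$, the $\pi$-partition argument of \cite{KKRH} supplies the invariance along $W^\chi$ that we get from zero entropy in Proposition~\ref{p:inv}. So the hypothesis on Lyapunov factors concerns opposite pairs.

\subsection{Uniform v. Non-Uniform Hyperbolicity}

Spatzier and Vinhage \cite{SV} classified totally Cartan actions, which have a dense set of Anosov elements. Under a transitivity assumption, such an action is homogeneous unless it has an Anosov flow as a factor. This is a case of the Katok--Spatzier conjecture. We follow them in building a Lie group out of flows along the Lyapunov foliations.

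Their arguments use continuous foliations and compactness. Our foliations exist only almost everywhere, and we do not know in advance that the derivative cocycles along them are cohomologous to constants. We therefore work on a frame bundle of infinite measure, and obtain cocycle rigidity only at the end.

\subsection{Analytic v. Smooth Actions}

Rodriguez Hertz and Wang \cite{RHW} recently classified ergodic volume preserving analytic actions of higher rank lattices on an open set. They too construct an analytic frame bundle carrying vector fields with constant brackets. Their charts come from cocycle superrigidity, which is not available for abelian groups. Ours come from Propositions~\ref{p:leaf} and~\ref{p:word}, the main new steps of this paper.

Analyticity is what lets us pass from formal to actual relations between opposite foliations. We do not prove Theorem~\ref{main} for $C^\infty$ actions, so it does not contain the $C^{1+\theta}$ results of \cite{KRH16,U}. Nor do we treat coarse Lyapunov spaces of higher dimension.

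\subsection{Miscellaneous Notation}

We write $A=\R^k$, and use $\alpha_t$ also for the induced maps on tangent vectors, frames and jets. A point is \emph{typical} if it lies in a suitable set of full measure. Invariance of measurable objects is meant modulo null sets. We fix an analytic embedding $M\subset\R^\ell$ and a complexification $M_\C\subset\C^\ell$, and $|\cdot|$ is the Euclidean norm.

\section{Outline of the Argument}

\begin{description}
\item[Flows on the Frame Bundle] A Lyapunov frame is a choice of a nonzero vector in each $E^\chi$. Affine parameters and holonomies give flows $u^\chi$ on the space $P$ of such frames. If $Z^\chi$ has zero entropy, then every $A$-invariant function that sees only the $\chi$-th vector of the frame is invariant under $u^\chi$. It follows that $u^\chi$ preserves the natural measure on $P$.

\item[Analyticity along Leaves] An invariant field of jets determines a finite dimensional space of functions on each leaf. By the previous item this space is translation invariant, so it consists of exponential polynomials. Hence the field is analytic along leaves.

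\item[Joint Analyticity] The two-constants theorem and contraction along a leaf bound the Taylor coefficients of any composition of the flows. So these compositions are analytic near the origin, and the flows are generated by analytic vector fields over an open set.

\item[The Transitive Group] The vector fields span a Lie algebra on a subbundle of $P$. A second use of the hypothesis shows that rectangles formed by opposite flows never leave the open set. Crossing the walls one at a time, we obtain an action of a Lie group $G$ with an orbit $G/\Gamma$ of positive measure.

\item[The Lattice] Return times to sets of finite measure single out a subgroup $L<G$ of the same dimension as $M$. We show that $\Gamma$ is a lattice in $L$.
\end{description}

\section{Preliminaries}

\subsection{Lyapunov Leaves}

We use the following facts; see \cite{KKRH,KK,BRHW} and \cite[Sections 3 and 5.1]{U}. For typical $x$ and $0\ne v\in E^\chi_x$ we have $\log|D\alpha_tv|=\chi(t)+o(|t|)$. For each $\varepsilon>0$ there is a measurable Lyapunov norm on $E^\chi$ with
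\begin{equation}\label{e:lyap}
e^{\chi(t)-\varepsilon|t|}|v|_\varepsilon\le|D\alpha_tv|_\varepsilon\le e^{\chi(t)+\varepsilon|t|}|v|_\varepsilon .
\end{equation}
There are diffeomorphisms $H_x=H^\chi_x:E^\chi_x\to W^\chi(x)$ with $H_x(0)=x$, $D_0H_x=\mathrm{id}$ and $\alpha_t\circ H_x=H_{\alpha_tx}\circ D\alpha_t$. For typical $x,y$ on one leaf, $H_y^{-1}\circ H_x$ is affine.

Given $\chi$, choose $a\in A$ with $\chi(a)<-\log3$ and put $f=\alpha_a$. Choose $\eta>0$ so small that $f^{\pm1}$, composed with an analytic retraction onto $M$, extend holomorphically to the $3\eta$-neighborhood of $M$ in $\C^\ell$. We also require the $2\eta$-balls in $M_\C$ centered on $M$ to lie in finitely many holomorphic charts.

\begin{lem}\label{l:disc}
The maps $H_x$ are analytic. There are a measurable norm $\|\cdot\|$ on $E^\chi$ and a constant $c>0$ such that, for typical $x$:
\begin{enumerate}
\item $H_x$ extends holomorphically to the unit disc $\DD_x\subset E^\chi_x\otimes\C$, with values within $\eta$ of $x$;
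\item $c\|v\|\le\|Df\,v\|\le\frac13\|v\|$ for $v\in E^\chi_x$;
\item $\log\|Df^nv\|=n\chi(a)+o(n)$ for $0\ne v\in E^\chi_x$.
\end{enumerate}
\end{lem}

\begin{proof}
The graph transform can be applied to the holomorphic extension of an element of the action, in complexified Pesin charts. So local stable manifolds are the real parts of holomorphic graphs of tempered size. Choose two regular elements, near opposite generic points of $\ker\chi$, at which $\chi$ is negative. The curve $W^\chi(x)$ lies in both of their stable manifolds, and the tangent spaces of these meet exactly in $E_x^\chi$. By the implicit function theorem, the curve is locally the real part of a holomorphic graph over a disc of tempered radius in $E_x^\chi\otimes\C$.

In these coordinates $f$ acts at $f^nx$ by $z\mapsto\lambda_nz+O(e^{\varepsilon n}z^2)$. The map $H_x^{-1}$ is the Koenigs limit of $(\lambda_0\cdots\lambda_{n-1})^{-1}f^n$, which converges uniformly on a small complex disc. Thus $H_x$ is analytic near $0$, and by equivariance it is analytic everywhere.

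Let $r(x)\le1$ be the largest Euclidean radius on which $H_x$ is holomorphic with values within $\eta$ of $x$. By the Schwarz lemma and equivariance, $\log r\circ f-\log r$ is bounded. A measurable function with bounded increments grows sublinearly along typical orbits. So, with $|v|_0=|v|/r(x)$, the series $\|v\|=\sum_{n\ge0}3^n|Df^nv|_0$ converges. We have $\|v\|\ge|v|_0$, which gives (1), and $\|v\|=|v|_0+3\|Df\,v\|$, which gives (2). Finally $\log(\|v\|/|v|)$ has bounded increments, which gives (3).
\end{proof}

\subsection{Holonomies and Frames}

\begin{lem}\label{l:hol}
Let $\gamma\in\Delta\setminus\{\chi\}$. For typical $x,y$ on a leaf of $W^\chi$ there are linear isomorphisms $h_{y,x}:E^\gamma_x\to E^\gamma_y$, measurable in $(x,y)$, that commute with $A$ and satisfy $h_{z,y}h_{y,x}=h_{z,x}$.
\end{lem}

\begin{proof}
Choose $a$ above so that the numbers $\lambda(a)$, $\lambda\in\Delta\cup\{0\}$, are distinct. Take unit vectors $v_n\in E^\gamma_{f^ny}$ with $Df\,v_n=\sigma_nv_{n+1}$. Project $v_n$ to $T_{f^nx}M$, and let $v_n^\lambda$ be its Oseledets components there. The two orbits converge exponentially and the Oseledets projections grow subexponentially. So for some $\delta>0$,
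\[
\sigma_nv^\lambda_{n+1}=Df\,v_n^\lambda+O(e^{-\delta n}),\qquad |v^\lambda_n|\le e^{o(n)} .
\]
The products of the $\sigma_n$ grow at the rate $\gamma(a)$. Iterate this recursion forward if $\lambda(a)<\gamma(a)$, and backward from infinity if $\lambda(a)>\gamma(a)$. In either case $v_n^\lambda\to0$ exponentially.

Hence the lines $E^\gamma_{f^nx}$ and $E^\gamma_{f^ny}$ approach each other exponentially, and so do the factors by which $Df$ stretches them. There is therefore a unique $h_{y,x}$ with $|Df^nh_{y,x}v-Df^nv|=o(|Df^nv|)$. Uniqueness gives the remaining assertions.
\end{proof}

Let $P$ be the space of \textbf{frames} $p=(x,(e_\chi)_{\chi\in\Delta})$ with $0\ne e_\chi\in E_x^\chi$, and let $\pi:P\to M$ be the projection. The group $D=(\R^\times)^\Delta$ rescales frames and commutes with the action of $A$ by derivatives. Both groups preserve the infinite measure $m=\mu\times\mathrm{Haar}_D$.

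Define $u^\chi_sp$ to be the frame at $H_x^\chi(se_\chi)$ obtained as follows. The vector $e_\chi$ is translated in the affine structure of the leaf, and the other vectors are moved by Lemma~\ref{l:hol}. Whenever the base points are typical,
\begin{equation}\label{e:rel}
u^\chi_su^\chi_{s'}=u^\chi_{s+s'},\qquad \alpha_tu_s^\chi=u_s^\chi\alpha_t,\qquad u^\chi_s(dp)=d\,u^\chi_{d_\chi s}p\quad(d\in D).
\end{equation}
These maps also act on the quotient $P^\chi=E^\chi\setminus0$ of $P$.

Let $\theta_p$ be the pullback to $\R$, under $s\mapsto H_x(se_\chi)$, of the conditional measure of $\mu$ on $W^\chi(x)$. It is a Radon measure defined up to a scalar, and it depends only on the image of $p$ in $P^\chi$. We have $\theta_{\alpha_tp}=\theta_p$, and $\theta_{u_sp}=\theta_p(\,\cdot+s)$ for $\theta_p$-almost every $s$. By Fubini's theorem, a set $N\subset P$ is null if and only if $\theta_p\{s:u_s^\chi p\in N\}=0$ for typical $p$.

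A function $\varphi$ on $P$ is \textbf{homogeneous} if $\varphi(dp)=\prod_\chi d_\chi^{n_\chi}\varphi(p)$ for some integers $n_\chi$. Its \textbf{weight} is the functional $\sum n_\chi\chi$.

\begin{lem}\label{l:weight}
An $A$-invariant homogeneous function of nonzero weight vanishes almost everywhere.
\end{lem}

\begin{proof}
Evaluate $|\varphi|$ on frames of unit vectors. Where the resulting function on $M$ is nonzero, it grows exponentially along the orbit of some element of $A$. This contradicts Poincar\'e recurrence.
\end{proof}

\section{On the Rank One Hypothesis}\label{s:hyp}

We first recall the time change of \cite{KKRH}. Fix $\chi$, a vector $w\in A$ with $\chi(w)=1$, and $\varepsilon<1/(2|w|)$. By \eqref{e:lyap}, $\log|e_\chi|_\varepsilon$ increases along the $\R w$-orbits in $P^\chi$ with speed between $1/2$ and $3/2$. So the double cover $M^\chi=\{|e_\chi|_\varepsilon=1\}$ of $M$ is a cross-section, and we identify it with $P^\chi/\R w$. It inherits a finite measure, equivalent to the lift of $\mu$. The maps
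\[
(x,e)\longmapsto(\alpha_tx,\;e^{-\chi(t)}D\alpha_te)
\]
descend to a measure preserving action on $M^\chi$, and from there to $M$. This action is $\beta^\chi$.

A function on $M^\chi$ is invariant under $\beta^\chi|_{\ker\chi}$ exactly when it is $A$-invariant as a function on $P^\chi$. So $Z^\chi$ is the space of ergodic components of $A$ on $P^\chi/\pm1$, and its flow is induced by rescaling. In other words it is the Mackey range of the cocycle $\log|D\alpha_t|_{E^\chi}|$. The space of ergodic components of $A$ on $P^\chi$ is at most two-to-one over $Z^\chi$, so its flow has the same entropy.

\emph{From now on $(\mu,\alpha)$ has full entropy and all its Lyapunov factors have zero entropy.}

\begin{prp}\label{p:inv}
Let $\varphi$ be an $A$-invariant measurable map from $P^\chi$ to a standard Borel space. Then $\varphi(u^\chi_sp)=\varphi(p)$ for typical $p$ and $\theta_p$-almost every $s$.
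\end{prp}

\begin{proof}
We add a random dyadic grid to each leaf, in order to get an increasing $\sigma$-algebra. Let $\Sigma$ be the compact group of sequences $b=(b_n)_{n\in\Z}$ with $b_n\in\R/2^n\Z$ and $b_{n+1}\equiv b_n$. Give it Haar measure. Let $I_n(b)$ be the interval $[s_0,s_0+2^n)$ that contains $0$ and has $b_n+s_0=0$. On $P^\chi\times\Sigma$ put
\[
u_s(p,b)=(u_s^\chi p,\;b+s),\qquad T_2(x,e,b)=(x,\;2e,\;b/2).
\]
Then $T_2u_s=u_{s/2}T_2$ and $I_n(b/2)=I_{n+1}(b)/2$. The map $T_2$ descends to an automorphism of the finite measure space $M^\chi\times\Sigma$. We regard functions on this space as $\R w$-invariant functions on $P^\chi\times\Sigma$.

Let $\mathcal A_n$ be the $\sigma$-algebra generated by those functions $\psi$ with $\psi(u_s(p,b))=\psi(p,b)$ for typical $(p,b)$ and $\theta_p$-almost every $s\in I_n(b)$. Then $T_2^{-1}\mathcal A_n=\mathcal A_{n+1}\subset\mathcal A_n$. For any bounded $\psi$, the $\theta_p$-average of $\psi(u_s(p,b))$ over $I_n(b)$ is $\mathcal A_n$-measurable. By martingale convergence on each leaf, it tends to $\psi$ almost everywhere as $n\to-\infty$. So the $\mathcal A_n$ generate the full $\sigma$-algebra.

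By the Rokhlin--Sinai theorem \cite{RS}, every factor of $T_2$ with zero entropy is then contained in $\bigcap_n\mathcal A_n$. The $A$-invariant functions on $P^\chi$ form such a factor. Since $\bigcup_nI_n(b)=\R$ for typical $b$, the proposition follows.
\end{proof}

The next step is the argument of \cite{KS,KKRH}.

\begin{prp}\label{p:leb}
The measures $\theta_p$ are Lebesgue measure. Consequently each $u^\chi$ is a flow on $P$ that preserves $m$.
\end{prp}

\begin{proof}
Apply Proposition~\ref{p:inv} to $p\mapsto\theta_p$, normalized on $[-1,1]$. It shows that $\theta_p(\,\cdot+s)$ is proportional to $\theta_p$ for $\theta_p$-almost every $s$. The $s$ with this property form a closed subgroup, which is $\R$ because $\theta_p$ has no atoms. So $\theta_p=e^{c(p)s}ds$. The function $c$ is $A$-invariant and homogeneous of weight $\chi$, so it vanishes.

Trivialize the frames over a leaf by transport. The conditional measure of $m$ there is $\mathrm{Leb}\times\mathrm{Haar}_D$. The map $u_s^\chi$ acts by $(y,d)\mapsto(y+sd_\chi,d)$, which preserves it.
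\end{proof}

\section{Analytic Structure on the Frame Bundle}

\subsection{Analyticity along Lyapunov Leaves}

Let $J\to M$ be the bundle of jets of functions, of some fixed order. An \textbf{invariant field} is a measurable, homogeneous, $A$-equivariant map $\xi:P\to J^*$ that covers $\pi$. The vector $e_\gamma$, regarded as a derivation, is an example.

\begin{prp}\label{p:leaf}
Let $\xi$ be an invariant field. For typical $p$, the map $s\mapsto\xi(u^\chi_sp)$ agrees almost everywhere with an analytic map on $\R$ whose value at $0$ is $\xi(p)$. If $\|e_\chi\|\le1$, this map extends holomorphically to the unit disc.
\end{prp}

The domain does not depend on the order of the jets. The space $\mathcal S$ in the proof is a linear analog of the sub-resonance polynomials of normal form theory \cite{KSa}.

\begin{proof}
Use the notation of Lemma~\ref{l:disc}. The bundle $J$ extends holomorphically over the discs $H_x(\DD_x)$. Choose $C$ so that $f^{\pm1}$ act on it with norm at most $e^C$, and choose $N$ with $3^N>e^{2C}$.

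Let $\mathcal S_x$ be the space of analytic sections $\sigma$ of $J$ along $W^\chi(x)$ with the following property. There are radii $r_n=e^{-o(n)}\le1$ such that $f^n_*\sigma$ extends holomorphically to $r_n\DD_{f^nx}$ and is bounded there by $e^{Cn+o(n)}$. By Lemma~\ref{l:disc}(3), this condition is unchanged when $x$ is replaced by another typical point of the leaf. For the same reason $(\alpha_t)_*\mathcal S_x=\mathcal S_{\alpha_tx}$. Since $f^n\DD_x\subset3^{-n}\DD_{f^nx}$, every $\sigma\in\mathcal S_x$ extends holomorphically to $\DD_x$.

\emph{The space $\mathcal S_x$ is finite dimensional.} Suppose $\sigma\in\mathcal S_x$ vanishes to order $N$ at $x$. By the Schwarz lemma, $f_*^n\sigma$ is at most $e^{Cn+o(n)}3^{-nN}$ on $f^n\DD_x$. Pulling back gives $|\sigma|\le e^{2Cn+o(n)}3^{-nN}\to0$.

\emph{The space $\mathcal S_x$ spans $J$ at every point of the leaf and of $\DD_x$.} The map $f$ acts on the $(N-1)$-jets at $x$ of sections of $J$ along the leaf. This is a bounded cocycle with bounded inverse, and it maps equivariantly onto $J$. By the Oseledets theorem, every vector of $J_x$ lifts to a jet whose forward exponent is at most $C$.

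Let $Q_n$ be the polynomial section over $\DD_{f^nx}$ that represents the $n$-th iterate of such a jet. Then $R_n=f^*Q_{n+1}-Q_n$ vanishes to order $N$, and both $Q_n$ and $R_n$ are bounded by $e^{Cn+o(n)}$. By the Schwarz lemma,
\[
\sigma_n=Q_n+\sum_{j\ge0}(f^j)^*R_{n+j}
\]
converges and is bounded by $e^{Cn+o(n)}$. Moreover $f^*\sigma_{n+1}=\sigma_n$. These sections define an element of $\mathcal S_x$ with the prescribed jet. Conversely, by Cauchy's estimates, the jet of any element of $\mathcal S_x$ has forward exponent at most $C$. So $\mathcal S_x$ depends measurably on $x$.

We have shown that $\mathcal S_x$ spans $J$ at $x$, and hence on a disc of positive measurable radius. By recurrence, some iterate of any given point of the leaf or of $\DD_x$ lies in such a disc. This proves the claim.

Now consider the finite dimensional space of measurable functions on $\R$
\[
\mathcal F_p=\bigl\{\,s\mapsto\langle\xi(u_s^\chi p),\,\sigma(H_x(se_\chi))\rangle\;:\;\sigma\in\mathcal S_x\bigr\}.
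\]
Rescaling $e_\gamma$ for $\gamma\ne\chi$ multiplies these functions by a constant. So $p\mapsto\mathcal F_p$ is an $A$-invariant map on $P^\chi$, and Proposition~\ref{p:inv} gives $\mathcal F_{u_rp}=\mathcal F_p$ for almost every $r$. On the other hand $\mathcal F_{u_rp}$ is the translate of $\mathcal F_p$ by $r$, because $\mathcal S_x$ depends only on the leaf. Hence $\mathcal F_p$ is invariant under almost all translations, and so under all of them.

Translation is continuous in measure, so it acts on $\mathcal F_p$ by a one-parameter group $e^{rB}$. For $\varphi\in\mathcal F_p$ we have $\varphi(s+r)=(e^{rB}\varphi)(s)$ for almost all $(s,r)$. Fixing $s$ shows that $\varphi$ is an exponential polynomial, and hence entire. Since $\mathcal S_x$ spans $J$ everywhere, these pairings determine $\xi(u_s^\chi p)$ analytically on $\R$ and holomorphically on the disc.

Finally, the set of $p$ at which the analytic version differs from $\xi(p)$ meets typical flow lines in null sets. So it is null.
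\end{proof}

\subsection{Joint Analyticity}

For a word $\ww=(\chi_1,\dots,\chi_N)$ in $\Delta$ and $s\in\R^N$, put
\[
\ww(s)=u^{\chi_N}_{s_N}\circ\dots\circ u^{\chi_1}_{s_1}.
\]

\begin{prp}\label{p:word}
For every word $\ww$ and typical $p$, the map $s\mapsto\pi(\ww(s)p)$ agrees almost everywhere near $0$ with an analytic germ $c_p:(\R^N,0)\to(M,\pi p)$. Setting some variables equal to zero gives the germ of the corresponding subword.
\end{prp}

The proof is in the tradition of Hartogs' theorem on separate analyticity. It uses the following form of the two-constants theorem.

\begin{lem}\label{l:two}
There is $\kappa<1$ with the following property. Let $y$ be continuous and subharmonic on the unit disc, with $0\le y\le\bar y$. Suppose $y\le K$ on a subset of $[-\frac13,\frac13]$ of length at least $\frac13$, where $K\ge0$. Then $y\le K+\kappa\bar y$ on $\{|z|\le\frac13\}$.
\end{lem}

\begin{proof}
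We may take the subset to be compact. Let $g$ be the Green potential of length measure on it. There are absolute constants $g_0,g_1>0$ with $g\le g_1$ everywhere and $g\ge g_0$ on $\{|z|\le\frac13\}$. By the maximum principle $y\le K+\bar y\,(1-g/g_1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:word}]
We use induction on the length, starting from the empty word. Assume the statement for all words of length at most $N$. Let $\ww$ have length $N$, and consider $(z,s)\mapsto\pi(\ww(s)u_z^\chi p)$.

Write $c_p(s)=\sum_\kk c_\kk(p)s^\kk$ for the germ of $\ww$, with $c_\kk(p)\in\R^\ell$. By \eqref{e:rel},
\[
c_{\alpha_tp}=\alpha_t\circ c_p,\qquad c_{dp}(s)=c_p(d_{\chi_1}s_1,\dots,d_{\chi_N}s_N).
\]
So the functional that sends a function $\varphi$ to the coefficient of $s^\kk$ in $\varphi\circ c_p$ is an invariant field. Proposition~\ref{p:leaf} therefore applies to each $c_\kk$.

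\emph{Step 1: convergence.} Let $p_x$ be a measurable choice of frames with $\|e_\chi\|=1$ and $|e_\gamma|=1$ for $\gamma\ne\chi$. The functions $z\mapsto c_\kk(u^\chi_zp_x)$ are holomorphic on the unit disc. Put
\[
y_n(x,z)=\max_{1\le|\kk|\le n}\frac1{|\kk|}\log^+|c_\kk(u^\chi_zp_x)|,\qquad\bar y_n(x)=\sup_{|z|<1}y_n(x,z).
\]
Each $y_n(x,\cdot)$ is continuous and subharmonic. We have $fp_x=d\,p_{fx}$, where $d=d(x)$ is bounded and $|d_\chi|\le\frac13$. Therefore
\[
c_{u_zp_x}(s)=f^{-1}\circ c_{u_{d_\chi z}p_{fx}}(d_{\chi_1}s_1,\dots,d_{\chi_N}s_N).
\]
This is an identity of formal series in $s$ for almost every real $z$, and hence for all $|z|<1$.

Suppose a formal series has its constant term within $\eta$ of $M$, and its coefficients of degree $1\le|\kk|\le n$ are bounded by $\rho^{|\kk|}$, with $\rho\ge1$. Its truncation at degree $n$ then maps a polydisc of radius $\delta/\rho$ into the $2\eta$-neighborhood of $M$, where $\delta>0$ is independent of $n$ and $\rho$. Compose the truncation with $f^{-1}$ and apply Cauchy's estimates. We obtain
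\begin{equation}\label{e:rec}
y_n(x,z)\le C+y_n(fx,d_\chi z),
\end{equation}
with $C$ independent of $n$, $x$ and $z$. In particular $\bar y_n(x)<\infty$.

By induction, $\sup_ny_n(x,z)<\infty$ for almost every real $z$. Let $B_K$ be the set of $x$ for which this supremum is at most $K$ on a subset of $[-\frac13,\frac13]$ of length at least $\frac13$. The sets $B_K$ increase to a set of full measure. So the $f$-orbit of a typical $x$ visits some $B_K$ with positive frequency. By \eqref{e:rec} and Lemma~\ref{l:two},
\[
\bar y_n(x)\le C+K+\kappa^{1_{B_K}(fx)}\,\bar y_n(fx).
\]
Let $\nu_j$ be the number of visits of $fx,\dots,f^jx$ to $B_K$. Iterating gives
\[
\bar y_n(x)\le(C+K)\sum_{i<j}\kappa^{\nu_i}+\kappa^{\nu_j}\bar y_n(f^jx).
\]
For fixed $n$, the last term tends to zero along a subsequence, by recurrence. The series $\sum_i\kappa^{\nu_i}$ converges and does not depend on $n$. Thus $\sup_n\bar y_n(x)<\infty$, and
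\[
\hat c(z,s)=\sum_\kk c_\kk(u^\chi_zp_x)\,s^\kk
\]
is analytic on a box $Q_0\times\dots\times Q_N$ around the origin.

\emph{Step 2: agreement.} Write $s_0=z$. Let $p_j$ be the frame reached from $p_x$ by applying the flows with times $s_0,\dots,s_j$. We claim that for almost every $(s_0,\dots,s_j)\in Q_0\times\dots\times Q_j$, the germ of the remaining word at $p_j$ is $\hat c(s_0,\dots,s_j,\cdot)$.

For $j=0$ this is the definition of $\hat c$. Assume it for $j$. The germ at $p_j$ agrees almost everywhere near $0$ with the map it represents. So the claim for $j+1$ holds for almost every small $s_{j+1}$. The Taylor coefficients of both germs in that claim are analytic in $s_{j+1}\in Q_{j+1}$, one by Step 1 and the other by Proposition~\ref{p:leaf}. So the claim holds for almost every $s_{j+1}\in Q_{j+1}$.

For $j=N$ the claim says that $\hat c$ agrees almost everywhere with $\pi(\ww(s)u^\chi_zp_x)$. Other frames over $x$ are obtained by rescaling. The statement about subwords follows from the formula for $\hat c$, induction, and the value at $0$ in Proposition~\ref{p:leaf}.
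\end{proof}

\subsection{Extension to an Open Set}

\begin{prp}\label{p:open}
There is an invariant open set $O\subset M$ of full measure on which $\mu$ is equivalent to Lebesgue measure, and on which the Oseledets splitting agrees almost everywhere with an analytic splitting. Let $\hat P\to O$ be the frame bundle of the latter. There are analytic vector fields $X_\chi$ on $\hat P$ such that, for typical $p$, the integral curve of $X_\chi$ through $p$ is complete and agrees almost everywhere with $s\mapsto u_s^\chi p$.
\end{prp}

\begin{proof}
Append the letter $\gamma$ to a word $\ww$, and differentiate the germ in the new variable at $0$. For almost every $s$ the result is the vector $e_\gamma$ of the frame $\ww(s)p$. So the frame $\ww(s)p\in(TM)^\Delta$ itself agrees almost everywhere near $0$ with an analytic map, whose value at $0$ is $p$.

Now let $\ww$ contain each letter once. Then $\phi_p(t,s)=\alpha_tc_p(s)$ is a local analytic diffeomorphism at the origin. Recall that the maps $\alpha_t\ww(s)$ preserve $m$. If $\mu(N)=0$, then by Fubini's theorem $\phi_p^{-1}(N)$ is null for almost every $p$. Using a countable base of $M$, we conclude that Lebesgue measure is absolutely continuous with respect to $\mu$ near almost every point.

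Conversely, suppose $\mu(N)>0$. The flows are continuous in measure, so $\phi_p(t,s)\in N$ for a set of $(p,t,s)$ of positive measure, with $(t,s)$ in the domain of $\phi_p$. So $N$ has positive Lebesgue measure.

The frames $\alpha_t\ww(s)p$ extend the line fields analytically near $\pi(p)$. The map $(d,t,s)\mapsto d\,\alpha_t\ww(s)p$ is a chart of the resulting frame bundle. Applying the first paragraph to $\ww$ with the letter $\chi$ appended, we see that $u^\chi_r$ agrees almost everywhere in this chart with an analytic local flow. Let $X_\chi$ be its generator.

These local extensions agree on overlaps, because they agree almost everywhere. Let $O$ be the union of their domains and of the $A$-translates of these domains.

For typical $x$, the integral curve through a frame over $x$ exists on $[-1,1]$, and agrees there with $u^\chi_sp$, as soon as $e_\chi$ is short enough. This property of a frame is $A$-invariant. Contracting $e_\chi$ along a recurrent orbit shows that it holds for all frames over typical points. Rescaling $e_\chi$ gives all times.
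\end{proof}

From now on $u^\chi$ denotes the flow of $X_\chi$. The relations \eqref{e:rel} hold on $\hat P$ wherever the flows are defined.

\section{The Transitive Group}

\subsection{Structure Constants}

The $X_\chi$ and the generators of $A$ and $D$ form a frame of $T\hat P$. Write
\[
[X_\chi,X_\lambda]=\sum_\gamma c^\gamma_{\chi\lambda}X_\gamma+c^0_{\chi\lambda},
\]
where $c^0_{\chi\lambda}$ takes values in the Lie algebra of $A\times D$. These coefficients are $A$-invariant and homogeneous, of weights $\chi+\lambda-\gamma$ and $\chi+\lambda$ respectively. By Lemma~\ref{l:weight}, only those of weight zero survive. The derivative of such a coefficient along any $X_\zeta$ has weight $\zeta$, so it vanishes too.

Let $\mathbf c$ be the tuple of all scalar coefficients. By ergodicity, the set of its nonzero entries is the same at typical points. On these entries $D$ acts by translations of $(\R^\times)^n$, through a homomorphism with closed image. By ergodicity again, $\mathbf c$ takes values in one $D$-orbit almost everywhere. This holds everywhere on $\hat P$, because $\mathbf c$ is constant along $A$ and the $X_\chi$.

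Fix a level set $P_0$ of $\mathbf c$. It is an analytic principal bundle over $O$ whose structure group $D_0\subset D$ is defined by the equations
\[
d_\chi d_\lambda=d_\gamma\ \text{ if }c^\gamma_{\chi\lambda}\ne0,\qquad d_\chi d_\lambda=1\ \text{ if }c^0_{\chi\lambda}\ne0 .
\]
Thus $D_0=\exp(\fk d)\times F_0$, where $\fk d\subset\R^\Delta$ is its Lie algebra and $F_0\subset\{\pm1\}^\Delta$. The surviving coefficients have weight zero, so
\begin{equation}\label{e:dt}
\mathbf d(t):=(\chi(t))_{\chi\in\Delta}\in\fk d\qquad(t\in A).
\end{equation}

The flows $u^\chi$ preserve $m$ and the level sets of $\mathbf c$. By $D$-equivariance they preserve the measure $\mu\times\mathrm{Haar}_{D_0}$ on $P_0$, which we again call $m$. On $P_0$ our vector fields span a Lie algebra of dimension $\dim P_0$:
\[
\fk g=\fk t\oplus\bigoplus_{\chi\in\Delta}\R X_\chi,\qquad\fk t=\fk a\oplus\fk d .
\]
Here $\fk a$, the Lie algebra of $A$, is central. Let $G$ be the simply connected group with this Lie algebra, with the sign convention that makes it act locally on $P_0$ from the left. Put $T=\exp\fk t$ and $U^\chi=\exp\R X_\chi$. The group $D_0$ acts on $G$ by automorphisms.

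\subsection{Completeness of Rectangles}

A local action by almost everywhere complete flows need not come from an action of the group. The horizontal and vertical flows of a translation surface with cone points are an example. The next lemma excludes this behavior.

\begin{lem}\label{l:rect}
Let $\chi\ne\lambda$. For every frame $p$ over a typical point, $u^\lambda_ru^\chi_sp$ is defined in $\hat P$ for all $(s,r)\in\R^2$.
\end{lem}

\begin{proof}
Let $\Theta_p(s)\in(0,\infty]$ be the largest $r$ such that the integral curve of $X_\lambda$ through $u_s^\chi p$ exists on $(-r,r)$. This function is lower semicontinuous, and it is infinite for almost every $s$.

If its minimum on $[-1,1]$ is finite, let $\varphi(p)$ be the leftmost point of $[-1,1]$ where the minimum is attained. Otherwise put $\varphi(p)=2$. Rescaling the vectors other than $e_\chi$ multiplies $\Theta_p$ by a constant. So $\varphi$ is an $A$-invariant function on $P^\chi$.

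Suppose $p$ is typical and $\varphi(p)=s_0\ne2$. By Proposition~\ref{p:inv}, $\varphi(u_s^\chi p)=s_0$ for almost every $s$. Then $\Theta_p(s+s_0)<\infty$ for almost every $s$, a contradiction. So $\varphi=2$ almost everywhere, and rescaling $e_\chi$ completes the proof.
\end{proof}

\subsection{Integration}

\begin{prp}\label{p:act}
The flows $u^\chi$ and the action of $T$ extend to a measure preserving action of $G$ on $(P_0,m)$, defined modulo null sets.
\end{prp}

\begin{proof}
We show that three kinds of relations in $G$ hold between the corresponding automorphisms of $(P_0,m)$.

(a) The relations in $T$, and those expressing the action of $T$ on each $U^\chi$, hold by \eqref{e:rel}.

(b) Let $\mathcal C$ be a Weyl chamber. Let $N^-_{\mathcal C}$ and $N^+_{\mathcal C}$ be the nilpotent groups generated by the $U^\chi$ with $\chi$ negative, respectively positive, on $\mathcal C$. Consider a relation among the generators of $N^-_{\mathcal C}$, and fix $a\in\mathcal C$. For typical $p$ there are infinitely many $n$ with $\alpha_{na}p=d_np_n$, where $d_n\in D_0$ and $p_n$ stays in a compact subset of $P_0$. Along this sequence $(d_n)_\chi\to0$ for each $\chi$ that is negative on $\mathcal C$.

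Conjugation by $d_n$ turns our relation into a relation in $G$ of the same length, with parameters tending to zero. For large $n$ this holds at $p_n$, by the local action. So the original relation holds at $\alpha_{na}p$, and hence at $p$. The same applies to $N^+_{\mathcal C}=N^-_{-\mathcal C}$.

(c) Let $\chi'$ be negatively proportional to $\chi$. Then $\fk t\oplus\R X_\chi\oplus\R X_{\chi'}$ is a subalgebra. So, for $(s,r)$ in a small square, we have in $G$
\[
u^\chi_su^{\chi'}_r=\tau\,u^{\chi'}_{r'}u^\chi_{s'},
\]
with $\tau\in T$, $r'$ and $s'$ analytic in $(s,r)$. Apply both sides to a typical $p$. By Lemma~\ref{l:rect} we obtain two analytic maps from the whole square to $P_0$. They agree near the origin, so they agree on the square.

Every $g$ near the identity has a unique factorization $g=n^-\tau n^+$ with $n^\pm\in N^\pm_{\mathcal C}$ and $\tau\in T$ small. By (a) and (b), it defines an automorphism $\rho_{\mathcal C}(g)$ of $(P_0,m)$.

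Let $\mathcal C'$ be adjacent to $\mathcal C$. Let $\chi$ and $\chi'$ be the exponents that vanish on the common wall and are negative and positive on $\mathcal C$; one of them may be absent. Let $N_0^\pm$ be generated by the groups whose exponents have the given sign on the interior of that wall. The two factorizations then take the forms
\[
N_0^-\,(U^\chi\,T\,U^{\chi'})\,N_0^+\qquad\text{and}\qquad N_0^-\,(U^{\chi'}T\,U^\chi)\,N_0^+ .
\]
By (a), (b) and (c), $\rho_{\mathcal C}=\rho_{\mathcal C'}$ near the identity. So all the $\rho_{\mathcal C}$ agree near the identity with a single map $\rho$.

We have $\rho(hg)=\rho(h)\rho(g)$ for small $g$ and small $h\in U^\chi$, as one sees by choosing $\mathcal C$ with $\chi$ negative on it. The same holds for small $h\in T$. Every small element of $G$ is a product of $|\Delta|+1$ such elements. So $\rho$ is a local homomorphism, and it extends to the simply connected group $G$.
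\end{proof}

By Mackey's theorem \cite{Mac}, we may realize this action on a standard Borel space isomorphic to $P_0$ modulo null sets. Near the identity, the orbit map of a typical point agrees almost everywhere with that of the local action, which is a local diffeomorphism. So typical orbits have positive measure and discrete stabilizers.

Fix such an orbit $Y=G/\Gamma$. The group $F_0$ normalizes the action and so permutes these orbits. The set $F_0Y$ is invariant under $A$ and $D_0$, so it has full measure. Let $F$ be the stabilizer of $Y$ in $F_0$. It acts on $Y$ by affine transformations, and
\[
(M,\mu)\cong(\exp(\fk d)\times F)\backslash Y .
\]
In particular $\exp(\fk d)\backslash Y$ is a finite extension of $(M,\mu)$, and has finite measure.

\section{The Lattice and Conclusion of Proof of the Main Theorem}

\subsection{Return Times}

Using \eqref{e:dt}, put
\[
\fk b=\{t-\mathbf d(t):t\in A\},\qquad\text{so that}\qquad\fk t=\fk b\oplus\fk d .
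\]
By \eqref{e:rel}, $[t-\mathbf d(t),X_\chi]=\chi(t)X_\chi$. So the weights of $\fk b$ on the lines $\R X_\chi$ are nonzero and distinct.

Fix a linear projection $\R^\Delta\to\fk d$. Let $\omega(y)\in\fk d$ be the projection of $(\log|e_\chi|)_\chi$, and define $\omega_\varepsilon$ in the same way from the Lyapunov norms. Both functions increase by $\delta$ under $e^\delta$, for $\delta\in\fk d$. For typical $y$ and $b\in\fk b$,
\begin{equation}\label{e:height}
\omega(e^by)=o(|b|),\qquad|\omega_\varepsilon(e^by)-\omega_\varepsilon(y)|\le C\varepsilon|b| .
\end{equation}

\begin{lem}\label{l:ret}
Let $B\subset Y$ be a set of positive measure on which $\omega$ is bounded, and let $b\in\fk b$. For almost every $y\in B$:
\begin{enumerate}
\item if $\tau_n\to\infty$ in $\fk t$ and $e^{\tau_n}y\in B$, then $\operatorname{dist}(\tau_n,\fk b)=o(|\tau_n|)$;
\item there are $s_n\to\infty$ and $\tau_n=s_nb+o(s_n)$ with $e^{\tau_n}y\in B$.
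\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{e:height}. For (2), Poincar\'e recurrence in $\exp(\fk d)\backslash Y$ gives $s_n\to\infty$ and $\delta_n\in\fk d$ with $e^{s_nb+\delta_n}y\in B$. By \eqref{e:height}, $\delta_n=o(s_n)$.
\end{proof}

This gives a version of the Borel density theorem.

\begin{lem}\label{l:dense}
The Zariski closure of $\Ad\Gamma$ contains $\Ad(\exp\fk b)$ and every $\Ad U^\chi$.
\end{lem}

\begin{proof}
By Chevalley's theorem, it suffices to consider a line $\R v$ preserved by $\Ad\Gamma$ in a rational representation of $\mathrm{GL}(\fk g)$. Decompose $gv$ into $\fk t$-weight components. Let $\zeta,\zeta'$ be two weights whose components do not vanish identically in $g$. The ratio of the norms of these components is a function on $Y$, finite and positive almost everywhere. The element $e^\tau$ multiplies it by $e^{(\zeta-\zeta')(\tau)}$.

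Apply Lemma~\ref{l:ret}(2) to a set on which the logarithm of this ratio is bounded. We get $\zeta=\zeta'$ on $\fk b$. So $Gv$ lies in one weight space of $\fk b$. Since $X_\chi$ shifts these weights, $X_\chi v=0$.
\end{proof}

\subsection{The Levi Decomposition}

The algebra $\fk t$ is diagonalizable over $\R$ and is its own centralizer. Let $\fk r$ be the radical of $\fk g$, and choose an $\operatorname{ad}\fk t$-invariant Levi subalgebra $\fk s$. Then $G=R\rtimes S$, and $\fk t=\fk t_S\oplus\fk t_R$ with $\fk t_S=\fk t\cap\fk s$ and $\fk t_R=\fk t\cap\fk r$. Here $\fk t_S$ is a split Cartan subalgebra of $\fk s$, and $\fk t_R$ centralizes $\fk s$. Each $X_\chi$ lies in $\fk s$ or in $\fk r$. The group $R$ is simply connected and solvable, with real adjoint eigenvalues. Let $\Lambda$ be the image of $\Gamma$ in $S$.

\begin{lem}\label{l:levi}
We have $\fk t_S\subset\fk b$, and $\Lambda$ is discrete.
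\end{lem}

\begin{proof}
Let $w\in S$ normalize $\fk t$. Choose $B$ of positive measure with $\omega$ bounded on both $B$ and $wB$. If $e^\tau y\in B$, then $e^{\Ad(w)\tau}wy\in wB$. Apply Lemma~\ref{l:ret}(2) to $B$ and Lemma~\ref{l:ret}(1) to $wB$. This gives $\Ad(w)\fk b=\fk b$.

Now let $w$ induce the reflection in a root of $\fk s$. That root does not vanish on $\fk b$, so its coroot lies in $\fk b$. The coroots span $\fk t_S$.

By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of $\Lambda$ has a solvable Lie algebra. This algebra is normalized by $\Lambda$, so by Lemma~\ref{l:dense} it is an ideal of $\fk s$. Hence it is zero.
\end{proof}

Every discrete subgroup of a group like $R$ is cocompact in a unique closed connected subgroup, its syndetic hull; see \cite{Un}. Let $R_1$ be the syndetic hull of $\Gamma\cap R$. It is normalized by $\Gamma$. By Lemma~\ref{l:dense}, its Lie algebra $\fk r_1$ is invariant under $\fk b$ and all the $U^\chi$. So $\fk r_1$ is the sum of $\fk t_1=\fk t\cap\fk r_1$ and some of the lines $\R X_\chi$, and it is an ideal of $\fk g$.

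\begin{prp}\label{p:latt}
The group $\Lambda$ is a lattice in $S$, and $\fk r_1$ contains every $X_\chi\in\fk r$.
\end{prp}

\begin{proof}
Put $R_2=\exp(\fk t_R)R_1$. This is a closed subgroup normalized by $S$. The space $V=R_2\backslash Y$ is the bundle over $S/\Lambda$ associated with the action of $\Gamma$ on the fiber $Q=R_2S\backslash G$. The group $S$ acts on $V$. We first construct an invariant probability measure on $V$ in the Lebesgue class.

Since $\fk t_S\subset\fk b$, there is a complement $\fk c\subset\fk t_R$ to $\fk b$ in $\fk t$. Take $\varepsilon$ small. By \eqref{e:height}, the map $c\mapsto\omega_\varepsilon(e^cy)$ from $\fk c$ to $\fk d$ is a small Lipschitz perturbation of a fixed linear isomorphism. So it is a homeomorphism, bi-Lipschitz uniformly in $y$.

The set $B=\{|\omega_\varepsilon|\le1\}$ has finite measure. The volume $j(y)$ of $\{c\in\fk c:e^cy\in B\}$ is bounded away from $0$ and $\infty$. So $\varphi=1_B/j$ is integrable, and
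\[
\int_{\fk c}\varphi(e^cy)\,dc=1 .
\]
By Fubini's theorem, $\int\psi\varphi\,dm$ is the same for all nonnegative $\varphi$ with this normalization, whenever $\psi$ is bounded and $\exp(\fk c)$-invariant. The $T$-translates of $\varphi$ have the same normalization. Hence the image of $\varphi m$ in $V$ is a finite measure that is invariant under $\exp\fk t_S$. It lies in the Lebesgue class.

The square root of this measure is a vector in the unitary representation of $S$ on half-densities on $V$, and it is fixed by $\exp\fk t_S$. By Mautner's lemma it is fixed by $S$. So the measure is $S$-invariant.

Projecting to $S/\Lambda$ shows that $\Lambda$ is a lattice. Disintegrating over $S/\Lambda$ gives a $\Gamma$-invariant probability measure on $Q$ in the Lebesgue class. Push it to a Grassmannian of $\fk g$ by
\[
R_2Sg\longmapsto\Ad(g^{-1})\fk q,\qquad\fk q=\fk s+\fk t_R+\fk r_1 .
\]
The stabilizer of a probability measure on a real projective space is algebraic \cite[Section 3.2]{Z}. So, by Lemma~\ref{l:dense}, each $U^\chi$ preserves the image measure. A recurrent point of a unipotent flow on projective space is fixed. Hence $U^\chi$ normalizes $\Ad(g^{-1})\fk q$ for almost every $g$, and so for $g=1$. Since $\fk t\subset\fk q$, we get $X_\chi\in\fk q$ for every $\chi$. This gives the second assertion.
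\end{proof}

\begin{lem}\label{l:hom}
The image $\bar\Lambda$ of $\Lambda$ in $\Ad S$ is a lattice whose irreducible factors have real rank at least two. Moreover $\Hom(\Lambda,\R)=0$.
\end{lem}

\begin{proof}
The group $\bar\Lambda$ is a lattice, and $\Lambda$ contains a finite index subgroup of the center of $S$ \cite[Corollary 5.17]{Rag}. Since $S$ is split, an irreducible factor of rank one would give a $G$-equivariant map $Y\to\mathrm{PSL}_2(\R)/\Lambda_1$ with $\Lambda_1$ a lattice. Let $\chi$ be a root of this factor.

That map is invariant under $A$ and under the identity component of $\{d\in D_0:d_\chi=1\}$. So it takes finitely many values on each typical fiber of $Y\to P^\chi$. This finite set of values is an $A$-invariant function on a subset of $P^\chi$ of positive measure, and $u^\chi$ moves it by the horocycle flow. Proposition~\ref{p:inv} would make it invariant under the horocycle flow, which is impossible. This proves the first assertion.

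It follows from \cite{BM} that every homogeneous quasimorphism on $\bar\Lambda$ vanishes. Let $\phi:\Lambda\to\R$ be a homomorphism. There is a continuous homogeneous quasimorphism $\tilde\phi$ on $S$ that agrees with $\phi$ on the intersection of $\Lambda$ with the center. Indeed, one can take a linear combination of the rotation numbers of the Hermitian factors \cite{GW}.

The difference $\tilde\phi|_\Lambda-\phi$ descends to $\bar\Lambda$, so it vanishes. Thus the continuous bounded class on $\Ad S$ defined by the coboundary of $\tilde\phi$ restricts to zero on $\bar\Lambda$. Restriction to a lattice is injective in bounded cohomology. So $\tilde\phi$ is a homomorphism of $S$, and hence it is zero.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{p:latt}, $G/R_1\cong S\times(\fk t_R/\fk t_1)$. The projection of $\Gamma$ to the vector group $\fk t_R/\fk t_1$ factors through $\Lambda$, so it is trivial by Lemma~\ref{l:hom}. Hence $\Gamma$ lies in the normal subgroup $L=R_1\rtimes S$. It is a lattice there, because $R_1/(\Gamma\cap R_1)$ is compact and $\Lambda$ is a lattice in $S$.

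We claim that $\fk b=\fk t_S\oplus\fk t_1$. Consider the $T$-equivariant map $Y\to G/L\cong\fk t/(\fk t_S\oplus\fk t_1)$. Apply Lemma~\ref{l:ret}(2) to a set on which it is bounded. This gives $\fk b\subset\fk t_S\oplus\fk t_1$. Conversely, $Y$ is a union of $L$-orbits of finite volume, so every one-parameter subgroup of $L$ is recurrent. By Lemma~\ref{l:ret}(1), $\fk t_S\oplus\fk t_1\subset\fk b$.

Therefore $G=L\rtimes\exp\fk d$, and $L/\Gamma$ is a cross-section for $\exp\fk d$ in $Y$. We identify $\exp(\fk d)\backslash Y$ with $L/\Gamma$. Then $\alpha_t$ becomes translation by
\[
\iota(t)=\exp(t-\mathbf d(t)),
\]
and the lift of $\mu$ becomes the $L$-invariant measure. The group $F$ permutes the $L$-orbits in $Y$, commutes with $\exp\fk d$, and consists of involutions. So it preserves $L/\Gamma$. It acts there affinely and commutes with $\iota$.

It remains to prove the regularity. Let $Y^\circ$ be the open set of points near which the measurable embedding $\Psi:Y\to P_0$ agrees almost everywhere with an analytic local diffeomorphism. It has full measure, as noted after Proposition~\ref{p:act}. It is invariant under $T$ and $F$, because these groups act analytically on $P_0$. The analytic version of $\Psi$ is injective on $Y^\circ$, since it is a local diffeomorphism that is injective almost everywhere. Its image is disjoint from its translates by $F_0\setminus F$, since these meet it in open null sets.

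Put $\mathcal U=Y^\circ\cap(L/\Gamma)$. The group $D_0$ acts freely on $P_0$. So $F$ acts freely on $\mathcal U$, and $\pi\circ\Psi$ induces the required diffeomorphism $\Phi$. The last assertion of the theorem follows from Lemma~\ref{l:hom} and Margulis' arithmeticity theorem \cite{Mar}.
\end{proof}

\begin{proof}[Proof of the corollaries]
For $y\in\mathcal U$ we have $\alpha_t\Psi(y)=e^{\mathbf d(t)}\Psi(\iota(t)y)$. Declaring the vectors of the frame $\Psi(y)$ to have length one gives the norms in Corollary~\ref{c1}. Its other assertions follow from the analyticity of $\Phi$ and $\Psi$.

For Corollary~\ref{c2}, let $N$ be the normal subgroup generated by the $U^\chi$, so that $L=\iota(A)N$. The projection of the suspension to $\mathbb T^k$ gives a map $L/\Gamma\to\mathbb T^k$ that is $N$-invariant and $A$-equivariant. Since $A$ acts locally freely on $\mathbb T^k$, the algebra $\fk b$ meets the Lie algebra of $N$ trivially. So $S$ is trivial, $N$ is nilpotent and $L/\Gamma$ is compact. The fibers over $\mathbb T^k$ are then finite unions of compact $N$-orbits, on which $\Z^k$ acts affinely. Restrict $\Phi$ to a fiber. A finite index subgroup of $\Z^k$ preserves each of these nilmanifolds, and its linear parts have the eigenvalues $e^{\chi(t)}$. So these numbers are algebraic units.

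For Corollary~\ref{c3}, suppose $S$ is trivial. If $\Delta$ is empty, $\alpha$ is a translation action on a torus. Otherwise, dividing by the nilradical of $L$ gives a torus factor of $L/\Gamma$ of positive dimension \cite[Theorem 3.3]{Rag}. The group $F$ commutes with $\iota(A)$, which acts transitively on this torus, so $F$ acts there by translations. In both cases $\alpha$ has a nonconstant eigenfunction. So weak mixing forces $S$ to be nontrivial, and then it has rank at least two by Lemma~\ref{l:hom}. Since $\fk t_S\subset\fk b$, the map $L/\Gamma\to\Ad S/\bar\Lambda$ gives the asserted factor.
\end{proof}

\end{document}
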